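\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{parskip}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
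\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Auteq}{Auteq}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Bl}{Bl}

\begin{document}

\title[Splitting symplectic mapping class groups]{Splitting the symplectic mapping class groups of some Weinstein 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(Y,D)$ be a log Calabi--Yau surface with split mixed Hodge structure and $M$ its Weinstein mirror. Hacking and Keating realised line bundles trivial on $D$, and automorphisms fixing $D$, by compactly supported symplectomorphisms of $M$. We extend this to an action of the whole group of compactly supported autoequivalences of $D^b\Coh Y$. We find a presentation of that group, for an arbitrary configuration of $(-2)$ curves, and prove that every relation holds up to symplectic isotopy. Thus the map from the symplectic mapping class group of $M$ to the compactly supported autoequivalences of its directed Fukaya category is a split surjection.
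\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context and main theorem}

The symplectic mapping class group $\pi_0\Symp_c(M)$ of a Weinstein manifold $M$ acts on the Fukaya categories of $M$. One would like to know which autoequivalences arise in this way, and which relations between them already hold up to isotopy. We study both questions for the mirrors of log Calabi--Yau surfaces.

\subsubsection*{Mirror symmetry context}
Let $(Y,D)$ be a log Calabi--Yau surface with maximal boundary, put $U=Y\backslash D$, and assume that the mixed Hodge structure of $U$ is split. Hacking and Keating \cite{HK1} construct a Weinstein four-manifold $M$, a Lefschetz fibration $w\colon M\to\bC$, and equivalences
$$
D(Y)\simeq D^b\cF^{\to}(w),\qquad D(U)\simeq D^b\cW(M).
$$
Let $\iota\colon D\to Y$ be the inclusion, and let $\Auteq_cD(Y)$ be the group of autoequivalences $\Phi$ with $\iota^*\circ\Phi\simeq\iota^*$. Since a compactly supported symplectomorphism does not move a fibre of $w$ near infinity, there is a homomorphism
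$$
r\colon \pi_0\Symp_c(M)\longrightarrow\Auteq_cD(Y).
$$

\subsubsection*{Known symplectomorphisms}
Let $Q\subset\Pic Y$ be the group of line bundles trivial on $D$, let $A$ be the group of automorphisms of $Y$ fixing $D$ pointwise, and let $\Delta$ be the set of $(-2)$ curves in $U$, which may be infinite. The main theorem of \cite{HK2} attaches a \emph{Lagrangian translation} $\sigma_\lambda$ to each $\lambda\in Q$ and a \emph{nodal slide recombination} $\check\varphi$ to each $\varphi\in A$, mirror to $\otimes\lambda$ and $\varphi_*$. These give an embedding of $Q\rtimes A$ in $\pi_0\Symp_c(M)$.

The same paper constructs Lagrangian spheres mirror to the sheaves $\cO_C(a)$, $C\in\Delta$. Their independence of an auxiliary toric model is left open \cite[Remark 5.4]{HK2}. It is conjectured there that $Q$, $A$ and the twists in these sheaves generate all compactly supported autoequivalences of $D(U)$ \cite[Conjecture 1.5]{HK2}.

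\subsubsection*{Main theorem}
Write $e^\lambda$ for the element of $Q\rtimes A$ given by $\lambda\in Q$. Let $G$ be the group generated by $Q\rtimes A$ and symbols $t_{C,a}$, for $C\in\Delta$ and $a\in\bZ$, subject to the following relations.
\begin{itemize}
\item[(R1)] $e^\lambda t_{C,a}e^{-\lambda}=t_{C,a+\lambda\cdot C}$ for $\lambda\in Q$, and $\varphi\, t_{C,a}\varphi^{-1}=t_{\varphi(C),a}$ for $\varphi\in A$.
\item[(R2)] $t_{C,a-1}t_{C,a}=e^C$.
\item[(R3)] $t_{C,a}$ and $t_{C',a'}$ commute if $C\cdot C'=0$, and satisfy the braid relation if $C\cdot C'=1$.
\end{itemize}
There is a homomorphism $\Theta\colon G\to\Auteq_cD(Y)$ sending $e^\lambda$, $\varphi$ and $t_{C,a}$ to $\otimes\lambda$, $\varphi_*$ and the spherical twist $T_{\cO_C(a)}$; see \cite{ST} and \cite[Lemma 4.15]{IU}.

\begin{theorem}\label{thm:main}
Let $(Y,D)$ be any log Calabi--Yau surface with maximal boundary and split mixed Hodge structure, and let $M$ be its mirror.
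\begin{enumerate}
\item (Theorem \ref{thm:presentation}.) The map $\Theta\colon G\to\Auteq_cD(Y)$ is an isomorphism.
\item (Theorem \ref{thm:action}.) There is a homomorphism $\rho\colon G\to\pi_0\Symp_c(M)$ sending $e^\lambda$ to $\sigma_\lambda$, $\varphi$ to $\check\varphi$, and $t_{C,a}$ to the Dehn twist in a Lagrangian sphere mirror to $\cO_C(a)$. For every $g\in G$, the action of $\rho(g)$ on $D^b\cW(M)$ is mirror to that of $\Theta(g)$ on $D(U)$.
\item (Theorem \ref{thm:splitting}.) The composite $r\circ\rho$ is an isomorphism. In particular $\rho$ is injective, $r$ is a split surjection, and
$$
\pi_0\Symp_c(M)\simeq\ker r\rtimes G.
$$
\end{enumerate}
\end{theorem}

Part (1) includes the conjecture above. Parts (2) and (3) enlarge the subgroup $Q\rtimes A$ of \cite{HK2} to a subgroup which acts faithfully on $D^b\cF^\to(w)$ and is maximal with this property.

\begin{example}
Let $M$ be the Milnor fibre of $x^p+y^q+z^n+xyz$, with $p,q,n\geq3$ not all equal to $3$. Here $D$ has three components \cite{Keating}, $A$ is trivial, and $\Delta$ is a basis of $Q$ with dual graph the tree $T_{p,q,n}$; compare \cite[Section 7]{HK2}. By (R2), the $t_{C,a}$ generate $G$. Theorem \ref{thm:main} lists all relations between the corresponding Dehn twists, and shows that they generate a retract of $\pi_0\Symp_c(M)$.
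\end{example}

\subsection{Proof sketches}

\subsubsection*{Generators and relations}
Fix an ample curve $\Gamma$ and $\Phi\in\Auteq_cD(Y)$. We use twists to simplify the highest cohomology sheaf of $\Phi(\cO_\Gamma)$, until we reach a sheaf with nef first Chern class. Generation follows because the process ends. Faithfulness follows because its end point, recorded in the abstract group $G$, does not depend on the choices made.

A single twist need not simplify anything, so we move through cosets of subgroups attached to ADE configurations. This part of the argument adapts OpenAI's proof of the $K(\pi,1)$ conjecture for Artin groups \cite{OAI}. We take three ideas from there: capping the cohomological degree, measuring cosets by a harmonic extension of the top layer, and excluding bad minima one layer at a time using convex combinations of subobjects. Our ADE configurations give affine braid groups rather than finite type ones, so the results of \cite{OAI} do not apply, and we use none of them. Tilting at the extreme cohomology of a brick goes back to \cite{IU,HW}.

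\subsubsection*{Lifting the relations}
The missing symplectic input is to compare spheres built from different toric models. We show that all toric models contracting $C$ give isotopic spheres, and that two curves as in (R3) are contracted by a common toric model. Both statements come from the minimal model programme on the surface obtained by contracting the curves.

\subsection{Earlier work and what remains}
Generation was known for chains and cycles of $(-2)$ curves \cite{IU,Uehara}. Faithfulness was known for affine braid groups of type $A$ \cite{IUU} and for finite ADE braid groups \cite{BT}. Related results for K3 categories have been announced by Fan--Lee--Li \cite{FLL}. Splittings of symplectic mapping class groups were obtained by Sheridan--Smith for two K3 surfaces \cite{SS} and by Keating--Smith for the conifold smoothing \cite{KS}; see also \cite{KSW}. Keating--Ward \cite{KW} extend nodal slide recombinations in another direction, to maps without compact support.

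The presentation of $G$ is modelled on van der Lek's extended Artin groups \cite{vdL}. Our $\rho$ is a candidate for the monodromy representation predicted in \cite[Section 1.5]{HK2}, but we do not identify it with a monodromy. The best possible statement would be that $\rho$ is an isomorphism. By Theorem \ref{thm:main} this is equivalent to $\ker r=1$, and we do not prove it.

\subsection*{Organisation of the paper}
Section \ref{sec:auteq} proves part (1) and involves no symplectic geometry. Section \ref{sec:background} states what we use from \cite{HK2}. Section \ref{sec:spheres} compares Lagrangian spheres across toric models. Section \ref{sec:splitting} proves parts (2) and (3) and gives applications.

\subsection*{Notation and conventions}
We work over $\bC$. Functors are derived and considered up to isomorphism, and $D(\cdot)$ means $D^b\Coh(\cdot)$. We say that $E$ is \emph{orthogonal} to $F$ if $\Hom^*(E,F)=0$. For objects of rank zero on $Y$ we have $\chi(E,F)=-c_1(E)\cdot c_1(F)$. We call $D$ \emph{semi-definite} if its intersection matrix is negative semi-definite and degenerate.

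\section{Autoequivalences of $D^b\Coh(Y)$}\label{sec:auteq}

\subsection{Affine braid groups}
Call a finite set $J\subset\Delta$ \emph{ADE} if it is negative definite; the empty set is allowed. Let $W_J$ be its Weyl group, let $V_J=\bR J$, and let $\{\omega_C\}\subset V_J$ be the basis dual to $J$ for the intersection form. The \emph{Weyl chamber} of $w\in W_J$ is the closed cone spanned by the \emph{rays} $w\omega_C$. We often use the negativity lemma: a divisor $y$ supported on $J$ with $y\cdot C\leq0$ for all $C\in J$ is effective.

For $C\in J$ put $S_C=\cO_C(-1)$ and $t_C=t_{C,-1}$. By (R3), reduced words define lifts $t_w\in G$ of the elements $w\in W_J$. Form the affine diagram $\hat J$ by adding one vertex $s$ to each connected component of $J$. If $Z$ is the fundamental cycle (highest root) of that component and $s_Z$ is its reflection, put
$$
S_s=\cO_Z(Z)[1],\qquad t_s=e^Zt_{s_Z}^{-1}.
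$$
For $s\in\hat J$ let $\alpha_s=c_1(S_s)$, and let $\bar s\in W_J$ be the reflection in $\alpha_s$. Let $\hat W_J$ be the affine Weyl group.

\begin{lemma}\label{lem:braid}
\begin{enumerate}
\item The $t_s$, $s\in\hat J$, satisfy the braid relations of $\hat W_J$, so that $t_v$ is defined for $v\in\hat W_J$. If $\mu\in\bZ J$ and $\mu\cdot C\leq0$ for all $C\in J$, then $e^\mu=t_v$ for some $v$.
\item If $w\in W_J$ and $w^{-1}\alpha_s$ is a positive root, then $t_st_w=t_{\bar sw}e^\mu$ for some $\mu\in\bZ J$.
\item $\Theta(t_s)=T_{S_s}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B'$ be the group generated by $\bZ J$ and the $t_{C,a}$, $C\in J$, subject to (R1)--(R3). The weight lattice $P$ of $J$ acts on $B'$ by the formula in (R1). Amalgamating along $\bZ J$ gives a group $(B'\rtimes P)/\bZ J$ containing $B'$, in which
\begin{equation}\label{eq:bernstein}
t_Ce^\lambda=e^\lambda t_C\ \text{ if }\lambda\cdot C=0,\qquad t_Ce^\lambda t_C=e^{\lambda+C}\ \text{ if }\lambda\cdot C=1.
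\end{equation}
With the braid relations, these form the Bernstein presentation of the extended affine braid group. The identities in (1) hold in that group \cite[Sections 3.1--3.3]{Macdonald}, hence in $B'$ and in $G$.

Part (2) is clear for $s\in J$. For an added vertex it is the identity $t_u^{-1}t_st_{s_Zu}=e^{u^{-1}Z}$ for $u^{-1}Z>0$, with $u=s_Zw$. This holds for $u=1$. Suppose we lengthen $u$ to $us_C$, keeping $u^{-1}Z$ positive. Then $Z\cdot uC$ is $0$ or $-1$, and accordingly $s_Zu$ gets longer or shorter. The two cases are the two relations in \eqref{eq:bernstein}.

For (3), write $Z=C_1+\dots+C_n$ with $(C_1+\dots+C_i)\cdot C_{i+1}=1$, and put $u=t_{C_n}\cdots t_{C_2}$. By \eqref{eq:bernstein} and (R2), $t_s=u\,t_{C_1,-2}\,u^{-1}$. The functor $\Theta(u)$ fixes $\cO_Y$, and by \eqref{eq:bernstein} it takes $\cO_Y(C_1)$ to $\cO_Y(Z)$. Taking cones, it sends $\cO_{C_1}(-2)$ to $\cO_Z(Z)$.
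\end{proof}

We write $T_v=\Theta(t_v)$.

\subsection{Perverse sheaves}\label{sec:perverse}
Let $\pi_J$ be the contraction of $J$. Let $\cP\subset\langle\Coh Y[1],\Coh Y\rangle$ be the tilt of $\Coh Y$ at the torsion class $\{R^1\pi_{J*}=0\}$. This is the category ${}^0\mathrm{Per}$ of \cite[Section 3]{VdB}. Its objects supported on $J$ form a finite length Serre subcategory $\cC$, with simple objects the $S_s$ \cite[Proposition 3.5.8]{VdB}. The group $K(\cC)$ is the root lattice of $\hat J$. We record three standard facts.

(P1) The heart $\cP$ is preserved by $\otimes K_Y$, so $\Ext^i$ between its objects vanishes for $i>2$. Hence, in the spectral sequence
$$
E_2^{p,q}=\bigoplus_n\Ext^p(H^nX,H^{n+q}X')\Longrightarrow\Hom^{p+q}(X,X')
$$
for cohomology in $\cP$, the column $p=1$ survives. This includes the case $\cP=\Coh Y$.

(P2) For $v\in\hat W_J$, the heart $T_v^{-1}\cP$ is the tilt $\langle\cF_v[1],{}^\perp\cF_v\rangle$ of $\cP$ at a torsion-free class $\cF_v\subset\cC$. The composition factors of objects of $\cF_v$ are indexed by letters of $v$. The object $T_v^{-1}S_s$ lies in $\cP$ if $sv>v$, and in $\cP[1]$ otherwise.

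Indeed, for $v=s$ the triangle defining the twist gives $T_s(S_s[1])=S_s$, and $T_sE\in\cP$ whenever $E\in\cP$ has $\Hom(E,S_s)=0$. So $\cF_s$ consists of the sums of copies of $S_s$. For the induction step, a simple object of a tilt lies in $\cP$ or in $\cP[1]$, and the sign of its class decides which.

(P3) For $w\in W_J$ the class $\cF_w$ consists of sheaves, so $T_w^{-1}\cP$ is a tilt of $\Coh Y$. Hence $\cP$ has a torsion pair
$$
\big(\cP\cap T_w\Coh Y[1],\ \ \cP\cap T_w\Coh Y\big).
$$
Its torsion class lies in $\cC$, and its torsion-free class is closed under quotients in $T_w\Coh Y$.

\subsection{Chambers, residues and alcoves}
The hyperplanes orthogonal to classes of square $-1$ or $-2$ are locally finite in the positive cone of $Y$. Take an ample class lying on none of them. Let $\Gamma$ be a very general curve in a large multiple of this class which is divisible by $3$. Then $\Gamma$ is smooth and connected, and no $(-1)$ curve outside $D$ passes through a point of $\Gamma\cap D$.

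Fix $\Phi\in\Auteq_cD(Y)$, and for $g\in G$ put $X_g=\Theta(g)\Phi(\cO_\Gamma)$. These objects have the following properties.
\begin{itemize}
\item[(X1)] $\Hom^{<0}(X_g,X_g)=0$ and $\Hom(X_g,X_g)=\bC$.
\item[(X2)] $\iota^*X_g\simeq\cO_{\Gamma\cap D}$. So $X_g$ has rank zero, and by adjunction each curve in its support is nef or belongs to $\Delta$.
\item[(X3)] $c_1(X_g)$ has positive square, is divisible by $3$, and is orthogonal to no class of square $-1$ or $-2$.
\end{itemize}
For (X3), note that $\Theta(g)\Phi$ preserves rank, as one sees on $D$. It therefore induces an isometry of $\Pic Y$, the quotient of the rank zero part of $K(Y)$ by the radical of $\chi$.

Fix a finite set $\Delta_0\subset\Delta$ containing all curves of $\Delta$ in the support of $X_1$. Let $G_0\subset G$ be generated by $Q$ and the $t_{C,a}$ with $C\in\Delta_0$. A \emph{chamber} is a coset $Qg\subset G_0$. It is \emph{terminal} if $X_g$ is a sheaf with nef first Chern class. Our goal is the following.

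\begin{proposition}\label{prop:terminal}
There is exactly one terminal chamber.
\end{proposition}

Join $Qg$ to $Qt_{C,a}^{-1}g$ by an edge of type $C$, for each $C\in\Delta_0$ and $a\in\bZ$. This is well defined by (R1). It is symmetric because (R2) gives
\begin{equation}\label{eq:symmetric}
Qt_{C,a}g=Qt_{C,a+1}^{-1}g.
\end{equation}
The resulting graph is connected.

A chamber $c=Qg$ is \emph{$b$-capped} if the cohomology sheaves $\cH^n(X_g)$ vanish for $n>b$. By (X2) this forces $b\geq0$. We then write $d(c)$ for the divisorial support of $\cH^b(X_g)$, with multiplicities.

Let $J\subset\Delta_0$ be ADE. A \emph{residue} $R$ of level $b$ and type $J$ is a connected component of the graph formed by the $b$-capped chambers and the edges with type in $J$. The level and type are part of the data. Twists in curves of $J$ do not change the coefficients of $d(c)$ outside $J$. Let $x(R)$ be the $\bQ$-divisor which has these coefficients outside $J$ and is orthogonal to $J$. It is effective, by the negativity lemma.

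From here until Section \ref{sec:descent}, fix $R$ and write $x=x(R)$. Fix also $g_0$ with $Qg_0\in R$, and let $B_J\subset G$ be generated by the $t_{C,a}$ with $C\in J$. An \emph{alcove} is an element $g\in B_Jg_0$ such that $Qg\in R$ and $X_g$ has no $\cP$-cohomology in degrees above $b$. For an alcove $g$, let $H_g\in\cP$ be the degree $b$ cohomology of $X_g$, and let $\cS_g$ be the set of subobjects of $H_g$ lying in $\cC$. Define
$$
c_w(g)=Qt_w^{-1}g\quad(w\in W_J),\qquad f_g(\theta)=\sup_{B\in\cS_g}\theta\cdot c_1(H_g/B)\quad(\theta\in V_J).
$$
Let $N_g=\{f_g\leq0\}$. This is a closed convex cone in $V_J$.

\begin{lemma}\label{lem:alcoves}
Let $g$ be an alcove.
\begin{enumerate}
\item The chambers $c_w(g)$ lie in $R$. The function $f_g$ is linear on each Weyl chamber, and $f_g(w\omega_C)$ is the coefficient of $C$ in $d(c_w(g))-x$.
\item Each $t_s^{-1}g$ is an alcove. The element $t_vg$ is an alcove if and only if $\Hom(H_g,\cF_v)=0$.
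\item If $t_sg$ is an alcove, then $c_w(g)=c_{\bar sw}(t_sg)$ whenever $w^{-1}\alpha_s>0$. Hence $f_g(\theta)=f_{t_sg}(\bar s\theta)$ whenever $\theta\cdot\alpha_s\geq0$.
\item Every chamber of $R$ is $Qh$ for some alcove $h$. Any two alcoves are joined by a chain of alcoves, each obtained from the last by some $t_s^{\pm1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $B_w\in\cS_g$ be the torsion part of $H_g$ for the pair in (P3). Then $c_w(g)$ is $b$-capped, with top cohomology sheaf $T_w^{-1}(H_g/B_w)$. Adjacent Weyl chambers give adjacent chambers, so all the $c_w(g)$ lie in $R$.

Let $\theta$ lie in the Weyl chamber of $w$. On $\cC$, the function $\theta\cdot c_1$ is non-positive on torsion objects and non-negative on torsion-free ones. So $\theta\cdot c_1(B)\geq\theta\cdot c_1(B\cap B_w)\geq\theta\cdot c_1(B_w)$ for $B\in\cS_g$. Thus $f_g(\theta)=w^{-1}\theta\cdot d(c_w(g))$, and (1) follows since $x$ is orthogonal to $V_J$.

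(2), (3) The conditions on cohomological degree follow from (P2), and the equality of chambers is Lemma \ref{lem:braid}(2). That equality also shows that these moves stay within $R$.

(4) If $h\in B_Jg_0$ and $Qh\in R$, then by Serre vanishing $e^\mu h$ is an alcove for some $\pi_J$-ample $\mu\in\bZ J$. By (2), an alcove $h$ is joined to $t_w^{-1}h$, which represents $c_w(h)$.

Two alcoves representing the same chamber differ by some $e^\lambda\in B_J$, and the action on $[\cO_Y]$ shows that $\lambda\in\bZ J$. Write $\lambda$ as a difference of two $\pi_J$-nef elements of $\bZ J$. Then Lemma \ref{lem:braid}(1) and part (2) join both alcoves to a third.

It remains to show that the two ends of any edge in $R$ are chambers $c_w(h)$ of a single alcove $h$. Write the edge as $\{Qh,Qt_{C,a}^{-1}h\}$. By \eqref{eq:symmetric}, exchanging its ends changes the parity of $a$. So, after multiplying $h$ by a power of $e^C$, we may assume $a=-1$.

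Both ends are $b$-capped and $T_C^{-1}\cO_C(-2)=\cO_C[-1]$, so $\Hom(\cH^b(X_h),\cO_C(-2))=0$. By Serre duality on $C$ and Nakayama's lemma, $R^1\pi_{C*}\cH^b(X_h)=0$. Choose $\mu\in\bZ J$ orthogonal to $C$ and positive on $J\backslash\{C\}$. By Serre vanishing, $e^{n\mu}h$ is an alcove for $n\gg0$, and it has the required property.
\end{proof}

\subsection{Moving between alcoves}

\begin{lemma}\label{lem:propagate}
Suppose that $g$ and $t_sg$ are alcoves and $N_g\neq0$. Then $N_g$ contains a non-zero vector $\theta$ with $\theta\cdot\alpha_s\geq0$.
\end{lemma}

\begin{proof}
Write $S=S_s$ and $\alpha=\alpha_s$. We may suppose that some $\theta\in N_g$ has $\theta\cdot\alpha<0$. Let $\theta'=\theta+\frac12(\theta\cdot\alpha)\alpha$ be its projection to $\alpha^\perp$.

Let $F=H_g/B$ with $B\in\cS_g$, and let $F_0$ be the quotient of $F$ by $\Hom(S,F)\otimes S$. Then $\Hom(S,F_0)=0$, as $S$ has no self-extensions. Also $\Hom(F_0,S)\subset\Hom(H_g,S)=0$. By Serre duality, $\alpha\cdot c_1(F_0)=\dim\Ext^1(F_0,S)\geq0$. Therefore
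$$
\theta'\cdot c_1(F)=\theta'\cdot c_1(F_0)\leq\theta\cdot c_1(F_0)\leq0.
$$
So $\theta'\in N_g$, and we are done unless $\theta'=0$.

If $\theta'=0$, both inequalities are equalities, so $\Ext^1(F_0,S)=0$. As $S$ is not a quotient of $F$, we get $F=F_0$. Hence $\theta\cdot c_1(F)=0$ for every $F$, and $-\theta\in N_g$.
\end{proof}

\begin{lemma}\label{lem:finite}
Suppose that $N_g$ is a linear subspace $L$. Let $\hat W_L\subset\hat W_J$ be generated by the $s$ with $\alpha_s\perp L$.
\begin{enumerate}
\item There are only finitely many $v\in\hat W_L$ such that $t_vg$ is an alcove.
\item If $L=0$, there is an alcove $\partial g=t_{v_0}g$ with the following property: for each alcove $t_vg$, $v\in\hat W_J$, we have $\partial g=t_ut_vg$ for some $u\in\hat W_J$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The group $\hat W_L$ is a product over the components $J_1$ of $J$, and a factor is finite unless $V_{J_1}\perp L$. Fix such a $J_1$, and let $\theta\in V_{J_1}$ be non-zero, so that $f_g(\theta)>0$. Say $\theta$ lies in the Weyl chamber of $w$.

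By Lemma \ref{lem:alcoves}(1), some $C\in J_1$ with $\theta\cdot wC>0$ occurs in $d(c_w(g))$. So $H_g/B_w$ has a quotient $T_w\cO_C(a)$ in $T_w\Coh Y$. By (P3) this quotient lies in $\cP$. Let $E$ be the image of $H_g$ in it, taken in $\cP$. Again by (P3), $T_w^{-1}E$ is a sheaf supported on $J_1$ which surjects onto $\cO_C(a)$. Thus $\theta\cdot c_1(E)>0$.

It follows that $H_g$ has finitely many quotients $E_i\in\cC$, supported on $J_1$, whose first Chern classes generate $V_{J_1}$ as a cone. If $t_vg$ is an alcove then $E_i\in{}^\perp\cF_v$, so $v[E_i]$ is the class of an object of $\cC$. The translation by $\mu\in\bZ J_1$ changes $[E_i]$ by $\mu\cdot c_1(E_i)$ times the null root. So the translation part of the $J_1$-component of $v$ is bounded.

(2) By (1), any $v$ with $t_vg$ an alcove can be lengthened on the left until it is maximal with this property. It is enough to show that a maximal $v$ is unique. We claim that for maximal $v$,
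$$
\cF_v=\{E\in\cC:\Hom(H_g,E)=0\}.
$$
This determines the classes of the simple objects of $T_v^{-1}\cC$, and so determines $v$.

If the claim fails, there is a non-zero $E\in\cC\cap{}^\perp\cF_v$ with $\Hom(H_g,E)=0$. Let $T_v^{-1}S_s$ be a simple subobject of $E$ in $T_v^{-1}\cP$. It does not lie in $\cP[1]$, so $sv>v$. By maximality $t_st_vg$ is not an alcove, so $S_s$ is a quotient of $H_{t_vg}$. Composing, we get a non-zero map $X_g[b]\to E$, and hence a non-zero map $H_g\to E$. This is a contradiction.
\end{proof}

The next lemma is where (X1) enters.

\begin{lemma}\label{lem:key}
Suppose that $x$ is nef and that $N_g$ is a linear subspace $L$. Then there is an alcove $h$, obtained from $g$ by multiplying by elements $t_s$ with $\alpha_s\perp L$, for which one of the following holds:
\begin{itemize}
\item[(a)] $N_h\supsetneq L$;
\item[(b)] $H_h=0$;
\item[(c)] $J=\emptyset$, $b=0$, and $Qh$ is terminal.
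\end{itemize}
\end{lemma}

\begin{proof}
Every such $h$ has $N_h\supset L$, by Lemma \ref{lem:alcoves}(3). Assume that (a) never holds, so that $N_h=L$ for all of them. Write $H^n$ for the $\cP$-cohomology of $X_h$. Call a pair $(s,m)$ \emph{bad} for $h$ if $\alpha_s\perp L$, the object $S_s$ is orthogonal to $H^n$ for all $n<m$, and $\Hom(S_s,H^m)\neq0$.

\emph{Step 1: we can remove all bad pairs.} Take a bad pair $(s,m)$ with $m$ minimal. The inclusion $S_s\to H^m$ lifts to a map $S_s\to X_h[m]$. If $S_s$ were a quotient of $H^b$, the composite $X_h[b]\to S_s\to X_h[m]$ would be non-zero on cohomology. By (X1) it would be an isomorphism, which contradicts (X2). So $t_sh$ is an alcove, and we replace $h$ by it.

The twist $T_s$ fixes $\tau_{<m}X_h$ and keeps $\tau_{\geq m}X_h$ in degrees $\geq m$. So the $H^n$ with $n<m$ do not change, and the minimal bad degree does not decrease.

Suppose the process never stops. From some alcove $h$ on, $m$ is constant. We claim that the letters used from then on form a reduced word. Suppose that the letters so far form a reduced word for $v$, and that the next is $s$. Then $T_v^{-1}S_s$ is orthogonal to $\tau_{<m}X_h$ and has a non-zero map to $X_h[m]$. So it does not lie in $\cP[1]$, and $sv>v$ by (P2). This proves the claim, which contradicts Lemma \ref{lem:finite}(1).

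\emph{Step 2: an alcove $h$ without bad pairs satisfies (b) or (c).} Write $H=H^b$, and for $B\in\cS_h$ write $c_1(H/B)=x+p_B$ with $p_B\in V_J$. The cone generated by the $p_B$ is polyhedral, by Lemma \ref{lem:alcoves}(1), and its polar is $L$. So it equals $L^\perp$. This has two consequences.
\begin{itemize}
\item Call $S_s$ \emph{inner} if it is a composition factor of some $B\in\cS_h$. Then $\alpha_s\perp L$ for every inner $S_s$.
\item The class $x$ is a convex combination of classes $c_1(H/B)$, in which any prescribed $B$ can be given positive weight.
\end{itemize}

We show by induction on $m<b$ that $H$ and all inner objects are orthogonal to $H^m$. Since there are no bad pairs, the induction hypothesis gives $\Hom(B,H^m)=0$ for all $B\in\cS_h$. By (P1) and (X1) we have $\Ext^1(H,H^m)=0$; for $m=b-1$ this uses that the identity of $X_h$ is detected in $E_2^{0,0}$. Hence $\Ext^1(H/B,H^m)=0$. Therefore
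$$
c_1(H/B)\cdot c_1(H^m)=-\dim\Hom^*(H/B,H^m)\leq0.
$$
On the other hand, $x$ is nef and orthogonal to $J$, while $c_1(H^m)$ is effective modulo $\bZ J$. So $x\cdot c_1(H^m)\geq0$. Taking convex combinations shows that every $H/B$ is orthogonal to $H^m$. This completes the induction, because an inner object is the kernel of a surjection $H/B\to H/B'$.

As there is no bad pair with $m=b$, no inner object maps to $H$. So $\cS_h=\{0\}$ and $c_1(H)=x$. Moreover $X_h\simeq\tau_{<b}X_h\oplus H[-b]$, by orthogonality. If $H\neq0$ then (X1) gives $X_h=H[-b]$. In that case $c_1(X_h)$ is orthogonal to $J$, so $J=\emptyset$ by (X3). Then $H$ is a sheaf, and $b=0$ by (X2).
\end{proof}

\subsection{The terminal chamber}\label{sec:descent}

\begin{proof}[Proof of Proposition \ref{prop:terminal}]
The \emph{height} of a residue $R$ of level $b$ and type $J$ is the triple $(b,|x(R)|,|J|)$, where $|x(R)|$ is the sum of the coefficients. Heights are ordered lexicographically. Denominators are bounded because $\Delta_0$ is finite, so this is a well-order.

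For residues of the same level, write $R'\subset R$ if both the type and the set of chambers of $R'$ are contained in those of $R$. Distinct residues related in this way are \emph{neighbours}. If $c$ is $(b-1)$-capped, we also declare the residues $\{c\}$ of type $\emptyset$ and levels $b-1$ and $b$ to be neighbours. Neighbours have different heights.

We label the residues by terminal chambers so that neighbours have equal labels, and so that a terminal chamber, viewed at level $0$, is labelled by itself. This proves the proposition. Existence is then clear. For uniqueness, a path between two terminal chambers is $b$-capped for some $b$, and so gives a chain of neighbours.

The labels are defined by induction on height. Given $R$, we must show that its lower neighbours all have the same label, and that it has none exactly when it is a terminal chamber at level $0$. Write $x=x(R)$. If $R\subset R'$ and $R'$ has type $J'$, the negativity lemma gives
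\begin{equation}\label{eq:up}
x(R')\geq x\ \text{ if }x\cdot C\geq0\text{ for all }C\in J',\qquad x(R')\leq x\ \text{ if }x\cdot C\leq0\text{ for all }C\in J'.
\end{equation}

\emph{Case 1: $x$ is not nef.} The set $K$ of curves $C$ with $x\cdot C<0$ is non-empty, and lies in $\Delta_0$ by (X2). We claim that $J\cup K$ is ADE.

Let $K'$ be a component of $J\cup K$ meeting $K$. As $x$ is effective and $x\cdot C\leq0$ on $K'$, all curves of $K'$ occur in $x$. The part of $x$ supported on $K'$ meets each of these curves non-positively, and at least one negatively. So $K'$ is negative definite \cite[Theorem 4.3]{Kac}.

Let $R^+\supset R$ have type $J\cup K$. It is lower than $R$, by \eqref{eq:up}. A lower neighbour contained in $R$ is contained in $R^+$. A lower neighbour $R'\supset R$ has type $J'$ meeting $K$, by \eqref{eq:up}. The residue of type $J\cup(J'\cap K)$ containing $R$ is then lower than $R$, and lies in both $R'$ and $R^+$. So every lower neighbour has the label of $R^+$.

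In the remaining cases $x$ is nef, so no residue containing $R$ is lower than $R$.

\emph{Case 2: $x$ is nef and $J=\emptyset$.} Here $R=\{c\}$. By Lemma \ref{lem:key}, either $c$ is $(b-1)$-capped and $R$ has a single lower neighbour, or $c$ is terminal, $b=0$, and $R$ has none.

\emph{Case 3: $x$ is nef and $J\neq\emptyset$.} Let $R'\subset R$ have type $I\subsetneq J$. The divisor $x(R')-x$ is supported on $J$ and orthogonal to $I$. So it is $\geq0$, or $\leq0$, as soon as its coefficients on $J\backslash I$ are.

Call a ray $w\omega_C$ \emph{low} for an alcove $g$ if it lies in $N_g$. A low ray determines the residue of type $J\backslash\{C\}$ containing $c_w(g)$. This residue is lower than $R$, by Lemma \ref{lem:alcoves}(1), and we give the ray its label.

Conversely, if $R'\subset R$ is lower than $R$, then some coefficient of $x(R')-x$ on $J\backslash I$ is non-positive. By Lemma \ref{lem:alcoves}(4), $R'$ is then contained in the residue of a low ray. So we must show that low rays exist, and that all low rays of all alcoves have the same label. Existence follows from Lemma \ref{lem:key} with $L=0$, since $f_g$ is linear on Weyl chambers.

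\emph{(i) A single alcove.} Two low rays in one Weyl chamber, of types $C$ and $C'$, have the same label. Indeed, their residues contain a common residue of type $J\backslash\{C,C'\}$, which is lower than $R$. Next, the smallest face of a Weyl chamber containing a point of $N_g\backslash0$ contains a low ray. So all low rays of $g$ have the same label whenever $N_g\backslash0$ is connected.

The only other possibility with $N_g\neq0$ is that $N_g$ is a line. Apply Lemma \ref{lem:key}. In case (a), both low rays of $g$ are low rays of $h$ with the same residues, by Lemma \ref{lem:alcoves}(3), and $N_h\backslash0$ is connected. Otherwise $H_h=0$ and $L=V_J$, so $|J|=1$ and $h=g$. The two chambers $c_w(g)$ are then adjacent and $(b-1)$-capped, so again the labels agree.

Thus each alcove with $N_g\neq0$ has a well-defined label.

\emph{(ii) Moving forwards.} Suppose that $N_g\neq0$ and that $t_sg$ is an alcove. By Lemma \ref{lem:propagate}, $g$ has a low ray in the half-space $\theta\cdot\alpha_s\geq0$. By Lemma \ref{lem:alcoves}(3), $N_{t_sg}\neq0$ and the two alcoves have the same label. The same then holds for any alcove $t_vg$.

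\emph{(iii) All alcoves.} Starting from an alcove $g$, form the sequence $g,\partial g,\partial^2g,\dots$ using Lemma \ref{lem:finite}(2), and stop at the first term with $N\neq0$. If the sequence stops, call $g$ \emph{good} and give it the label of the last term.

Let $g$ and $t_sg$ be alcoves, one of them good. Put $h_0=g$, $h_1=t_sg$, and $h_{i+2}=\partial h_i$ as long as $N_{h_i}=0$. By Lemma \ref{lem:finite}(2) and induction, each $h_{i+1}$ equals $t_uh_i$ for some $u\in\hat W_J$. Let $i$ be the first index with $N_{h_i}\neq0$. By (ii), $N_{h_{i+1}}\neq0$ as well, with the same label. So both alcoves are good, with the same label.

By Lemma \ref{lem:alcoves}(4), all alcoves are good and have the same label. This finishes Case 3.
\end{proof}

\subsection{Generators and relations}

\begin{theorem}\label{thm:presentation}
The map $\Theta\colon G\to\Auteq_cD(Y)$ is an isomorphism.
\end{theorem}

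\begin{proof}
\emph{Injectivity.} An element of the kernel can be written $g\varphi$, with $\varphi\in A$ and $g\in G_0$ for some finite $\Delta_0$. Its action on a general skyscraper sheaf shows that $\varphi=1$. Apply Proposition \ref{prop:terminal} with $\Phi$ the identity. Both $Q$ and $Qg$ are terminal, so $g\in Q$. Hence $g=1$.

\emph{Surjectivity.} Given $\Phi$, let $Qg$ be terminal. Put $\Psi=\Theta(g)\Phi$, $H=\Psi(\cO_\Gamma)$ and $x=c_1(H)$. For $p\in Y$ let $P=\Psi(\cO_p)$. The support of $P$ meets $D$ in at most one point. By (P1),
$$
\sum_nx\cdot c_1(\cH^nP)\ \leq\ \sum_n\dim\Ext^1(H,\cH^nP)\ \leq\ \dim\Hom^*(\cO_\Gamma,\cO_p)\ \leq\ 2.
$$
Since $x$ is nef and divisible by $3$, it is orthogonal to every curve in the support of $P$. Such a curve is not contained in $D$, so by the Hodge index theorem and adjunction it has square $-1$ or $-2$. This is excluded by (X3).

So $P$ has zero-dimensional support, and is a shifted skyscraper sheaf \cite[Lemma 4.5]{Huybrechts}. It follows that $\Psi=(\otimes\lambda)\circ\varphi_*[n]$ for a line bundle $\lambda$ and an automorphism $\varphi$ \cite[Corollaries 5.23 and 6.14]{Huybrechts}. Applying $\iota^*\Psi\simeq\iota^*$ to $\cO_Y$ and to the points of $D$ gives $n=0$, $\lambda\in Q$ and $\varphi\in A$.
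\end{proof}

\section{Mirror symmetry for log Calabi--Yau surfaces: background}\label{sec:background}

A \emph{toric model} is a morphism $f$ from a corner blow-up of $(Y,D)$ to a toric pair, obtained by blowing up smooth points of the boundary. We ignore further corner blow-ups. In our setting, the boundary divisor with primitive ray $v$ is blown up $m_v$ times over a single point.

The model $f$ determines an almost-toric manifold $M_f$, with $m_v$ nodes on the ray through $v$ and invariant line $\bR v$ \cite[Theorem 3.3]{HK2}. Consider the toric ruling with sections indexed by $\pm v$. The preimage of its fibre through the blown-up points is a chain of $m_v+m_{-v}+1$ curves, and $f$ contracts all but one of them. The members of the chain other than its ends are $(-2)$ curves. They correspond, in order, to the segments between consecutive nodes on $\bR v$, and the contracted ones correspond to the segments which miss the origin.

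An \emph{elementary transformation} replaces the uncontracted member of such a chain by an adjacent one. On $M_f$ it slides one node through the origin and transfers its cut. We use the following results of \cite{HK2}.

(M1) Any two toric models are joined by a sequence of elementary transformations (Proposition 3.5). The resulting identification $M_f\simeq M_{f'}$ is independent of the sequence, up to compactly supported isotopy (Proposition 6.6). It respects the mirror equivalences and Lagrangian translations (Section 3.2 and Lemma 4.15). We use it to identify each $M_f$ with $M$.

(M2) The map $\sigma_\lambda$ acts by a translation on each fibre of $M_f$. The map $\check\varphi$ is the tautological identification $M_f=M_{f\circ\varphi^{-1}}$ followed by the one in (M1). They define a homomorphism $Q\rtimes A\to\pi_0\Symp_c(M)$, whose action on $D^b\cW(M)$ is mirror to the action on $D(U)$ (Theorems 5.5, 6.1 and 7.1).

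(M3) Every $C\in\Delta$ is contracted by some toric model $f$ (Proposition 5.1). Near the segment of $C$, the manifold $M_f$ is modelled on the conic fibration $\{xy+(z-1)(z-2)=0\}\to\bC^*_z$, with $|z|$ the coordinate along the segment (Section 6.4).

Call the matching sphere of a path from $1$ to $2$ along which $|z|$ increases a \emph{segment sphere} for $C$. Up to Lagrangian isotopy there is one for each winding number. These are the spheres $s^f_{C,a}$, $a\in\bZ$, and $s^f_{C,a}$ is mirror to $\cO_C(a)$ up to shift (Proposition 5.2). Their Dehn twists satisfy (Lemma 6.13)
$$
\tau_{s^f_{C,a-1}}\circ\tau_{s^f_{C,a}}=\sigma_C.
$$

(M4) A compactly supported symplectomorphism has a canonical grading. Its action on $D^b\cF^\to(w)$ defines the homomorphism $r$, and restricts to its action on $D^b\cW(M)$ (Sections 2.4 and 4.2, and the proof of Theorem 5.5).

\section{Lagrangian spheres and changes of toric model}\label{sec:spheres}

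\subsection{Models}
A \emph{model} is a smooth log Calabi--Yau pair $(Y',D')$ obtained from $(Y,D)$ by corner blow-ups followed by contractions of $(-1)$ curves. It again has split mixed Hodge structure, and its toric models are toric models of $(Y,D)$.

\begin{lemma}\label{lem:bisection}
Let $(Y',D')$ be a model which is a Hirzebruch surface, and suppose that the horizontal part $B$ of $D'$ is irreducible. Let $p\in B$ be a smooth point of $D'$. After corner blow-ups and contractions away from the fibre through $p$, we may assume that $Y'=\bP^1\times\bP^1$ and $D'=B+F$ with $F$ a fibre. The member $E_0$ of the other ruling through $p$ then satisfies $E_0\cdot B=E_0\cdot F=1$.
\end{lemma}

\begin{proof}
If $D'=B$, blow up its node and contract the strict transform of the fibre through it. So we may assume that $D'=B+F$ on $\bF_n$. The minimal section has intersection number $1-n$ with $B$, so $n\leq1$. If $n=1$, blow up a node of $D'$ and contract $F$. The last statement follows from $B+F=-K_{Y'}$.
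\end{proof}

\subsection{Independence of choices}
The following confirms the expectation on isotopy classes in \cite[Remark 5.4]{HK2}.

\begin{proposition}\label{prop:independent}
The Hamiltonian isotopy class $s_{C,a}$ of $s^f_{C,a}\subset M$ is independent of the toric model $f$ contracting $C$.
\end{proposition}

\begin{proof}
Call two toric models contracting $C$ \emph{equivalent} if their segment spheres for $C$ agree up to Lagrangian isotopy. The index $a$ is determined by the mirror object, and a Lagrangian isotopy of spheres extends to a compactly supported Hamiltonian isotopy. So it is enough to prove that there is only one equivalence class.

\emph{Step 1: models contracting $C$.} An elementary transformation between two toric models which both contract $C$ leaves the segment of $C$ untouched. So the two are equivalent. Apply the first statement of (M1) to a model $Y'$ in which $C$ is contracted. It shows that all toric models of $Y'$ lie in one class, which we call $\kappa(Y')$. This class is unchanged by corner blow-ups and by further contractions.

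Suppose that $C$ is still a $(-2)$ curve in some model, and that $E$ is a $(-1)$ curve there with $E\cdot C=1$. Write $\kappa(E)$ for the class of the model obtained by contracting $E$ and then $C$.

\emph{Step 2: if $E,C,E'$ is a $(-1,-2,-1)$ chain in a model of Picard rank $4$, then $\kappa(E)=\kappa(E')$.} The chain is a fibre of a ruling. Since $C$ misses the boundary, neither $E$ nor $E'$ is a boundary component.

First suppose that the boundary contains two sections. Contract $E$ and $C$. If the sections meet, blow up each intersection point and contract the fibre through it. This gives a toric model compatible with the ruling. Two elementary transformations along the ruling turn it into one which contracts $E'$ and $C$. On the mirror side, the two ends of the segment of $C$ slide through the origin one after the other. They remain consecutive nodes on their line, so the segment spheres move in a continuous family. The two toric models are therefore equivalent.

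Otherwise the boundary contains an irreducible bisection. Contract $E$ and $C$ to a point $p$ and apply Lemma \ref{lem:bisection}; its modifications do not change $\kappa(E)$ or $\kappa(E')$. The strict transform of $E_0$ is a $(-1)$ curve which meets $C$ once and misses $E$ and $E'$. Both $E+C+E_0$ and $E'+C+E_0$ are fibres of rulings having $F$ as a section. By the first case, $\kappa(E)=\kappa(E_0)=\kappa(E')$.

\emph{Step 3: extremal rays.} Let $Z$ be a projective rational surface with Du Val singularities. We claim that any two $K_Z$-negative extremal rays are joined by a chain of two-dimensional $K_Z$-negative faces of the cone of curves. This is the usual argument from the Sarkisov programme, compare \cite{HM}.

For a real ample class $\eta$, let $t$ be maximal with $\eta+tK_Z$ nef, and let $F(\eta)$ be the face on which this class vanishes. By the cone theorem \cite[Theorem 3.7]{KM}, $F(\eta)$ is non-zero and polyhedral, $F(\eta')\subset F(\eta)$ for $\eta'$ near $\eta$, and every $K_Z$-negative extremal ray is some $F(\eta)$. The claim follows because the ample cone and the edge graph of a polytope are connected.

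\emph{Step 4: induction.} Let $Z$ be obtained from a model by contracting $C$ to an $A_1$ point, and suppose that $Z$ has Picard rank at least $2$. We show by induction on the rank that $Z$ has birational morphisms to smooth models, and that all of these have the same class $\kappa(Z)$. This proves the proposition, since any two toric models contracting $C$ are dominated by such a $Z$.

In rank $2$, the resolution of $Z$ is a Hirzebruch surface blown up once. Its negative curves form a chain $C,E,E'$ with $E$ and $E'$ of square $-1$. So it is $\Bl_p\bF_2$ with $p\notin C$, and the only smooth model dominated by $Z$ is given by contracting $E$, the fibre through $p$.

In rank at least $3$, every $K_Z$-negative extremal ray $\ell$ is spanned by the image of a $(-1)$ curve meeting $C$ at most once. Its contraction $Z_\ell$ is either a smooth model or of the same kind as $Z$, so $\kappa(Z_\ell)$ is defined. Every birational morphism from $Z$ to a smooth surface factors through some $Z_\ell$. By Step 3, it remains to show that $\kappa(Z_\ell)=\kappa(Z_{\ell'})$ when $\ell$ and $\ell'$ span a face. Let $Z\to Z'$ contract that face. There are three cases.
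\begin{itemize}
\item $Z'$ is a surface which is smooth or has rank at least $2$. Then both classes equal $\kappa(Z')$.
\item $Z'$ is a curve. Then the resolution of $Z$ has rank $4$, and the fibre containing $C$ is a chain $E,C,E'$ whose ends span $\ell$ and $\ell'$. Step 2 applies.
\item $Z'$ is singular of rank $1$, with resolution $\bF_2$. Then $Z_\ell$ and $Z_{\ell'}$ are its blow-ups at boundary points $p$ and $p'$. Let $q$ be a node of the boundary, and write $E_p$ for the fibre through $p$. The fibre $E_q$ meets the boundary only at $q$. So either $p=q$, or $E_p,C,E_q$ is a chain as in Step 2 on $\Bl_{p,q}\bF_2$. Hence $\kappa(E_p)=\kappa(E_q)$, and likewise $\kappa(E_{p'})=\kappa(E_q)$.\qedhere
\end{itemize}
\end{proof}

\subsection{Pairs of curves}

\begin{proposition}\label{prop:pairs}
If $C,C'\in\Delta$ and $C\cdot C'\in\{0,1\}$, then some toric model contracts both $C$ and $C'$.
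\end{proposition}

\begin{proof}
It is enough to find a model, unchanged near $C\cup C'$, which contains a $(-1)$ curve $E$ with $E\cdot(C+C')=1$. Indeed, say $E$ meets $C$, and contract $E$ and then $C$. The curve $C'$ becomes a $(-1)$ curve, which we contract, or remains a $(-2)$ curve, to which (M3) applies.

Contract $(-1)$ curves disjoint from $C\cup C'$ for as long as possible, and call the result $Y'$. Let $Z$ be the contraction of $C\cup C'$ in $Y'$, and take a $K_Z$-negative extremal ray. If its contraction is birational, the ray is spanned by the image of a $(-1)$ curve $E$. That image has negative square, which forces $E\cdot(C+C')\leq1$, and we are done.

A rational surface of Picard rank $3$ has at most one $(-2)$ curve, so $Z$ does not have rank $1$. The remaining possibility is that $Z$ has rank $2$ and is ruled. Then $Y'$ has rank $4$, and $C$ and $C'$ are vertical. So there is a fibre $C+2E+C'$.

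The boundary meets this fibre only in $E$, so its horizontal part is an irreducible bisection. Contract $E$ and then $C$ to a point $p$, and apply Lemma \ref{lem:bisection}. The strict transform of $E_0$ is a $(-1)$ curve which meets $C$ once and misses $C'$.
\end{proof}

\section{The splitting and applications}\label{sec:splitting}

\subsection{Relations between symplectomorphisms}

\begin{theorem}\label{thm:action}
The assignments $e^\lambda\mapsto\sigma_\lambda$, $\varphi\mapsto\check\varphi$ and $t_{C,a}\mapsto\tau_{s_{C,a}}$ define a homomorphism $\rho\colon G\to\pi_0\Symp_c(M)$. For each $g\in G$, the autoequivalences $r\rho(g)$ and $\Theta(g)$ agree on $D(U)$.
\end{theorem}

\begin{proof}
The relations of $Q\rtimes A$ hold by (M2), and (R2) holds by (M3). By Proposition \ref{prop:independent}, each remaining relation may be checked in any toric model contracting the curves involved.

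The translation $\sigma_\lambda$ preserves the torus fibres and commutes with the circle action near the segment of $C$. So it takes $s_{C,a}$ to a segment sphere. That sphere is mirror to $\cO_C(a+\lambda\cdot C)$, so it is $s_{C,a+\lambda\cdot C}$.

If $f$ contracts $C$, then $f\circ\varphi^{-1}$ contracts $\varphi(C)$. By (M2), $\check\varphi$ takes $s^f_{C,a}$ to a segment sphere for $\varphi(C)$ in the model $f\circ\varphi^{-1}$. That sphere is mirror to $\cO_{\varphi(C)}(a)$, so it is $s_{\varphi(C),a}$. This proves (R1).

For (R3), use a toric model from Proposition \ref{prop:pairs}. If $C\cdot C'=0$, the two segments are disjoint, and so are the spheres. If $C\cdot C'=1$, the segments are consecutive on one ray. The spheres are then matching spheres of paths which meet only in a common end point. After a small isotopy they meet transversely in one point, so their Dehn twists satisfy the braid relation \cite[Appendix]{Seidel99}.

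The last statement can be checked on generators. For $Q\rtimes A$ it is (M2). A Dehn twist acts on objects as the corresponding spherical twist \cite{Seidel03,SeidelBook}. This suffices, because an autoequivalence of $D(Y)$ fixing $\cO_Y$ and every skyscraper sheaf is the identity.
\end{proof}

\subsection{The splitting}
Let $Q_0\subset Q$ be the subgroup of classes supported on $D$. It is zero unless $D$ is semi-definite. In that case it is generated by the fibre class $z$ of an elliptic fibration on $Y$ with a section \cite[Sections 2.2 and 2.4]{HK2}.

\begin{lemma}\label{lem:kernel}
The kernel of the action of $G$ on $D(U)$ is $Q_0$.
\end{lemma}

\begin{proof}
Suppose that $g$ acts trivially on $D(U)$. For $p\in U$ the object $\Theta(g)\cO_p$ is supported in $U$, so it is $\cO_p$. The same holds for $p\in D$, since it holds for each generator of $G$. So $\Theta(g)$ is the tensor product with a line bundle which is trivial on both $D$ and $U$. By Theorem \ref{thm:presentation}, $g\in Q_0$. The converse is clear.
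\end{proof}

\begin{theorem}\label{thm:splitting}
The map $r\circ\rho\colon G\to\Auteq_cD(Y)$ is an isomorphism. If $D$ is not semi-definite, it equals $\Theta$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:action} and Lemma \ref{lem:kernel}, the endomorphism $\Theta^{-1}r\rho$ of $G$ induces the identity on $G/Q_0$. This settles the case $Q_0=0$.

In the semi-definite case we have $r(\sigma_z)=\otimes z^n$ for some $n\in\bZ$, and we must show that $n=\pm1$. Since $z\cdot z=0$, the endomorphism $r(\sigma_z)_*-1$ of $K(Y)$ is $n$ times $(\otimes z)_*-1$. So it is enough to find a primitive element in its image.

Let $\Sigma$ be a fibre of $w$ near infinity. The thimbles identify $K(Y)$ with $H_2(M,\Sigma)$. The identification respects the action of $\sigma_z$, because Euler pairings with thimbles are intersection numbers. Moreover $H_2(M)$ is a primitive sublattice of $H_2(M,\Sigma)$, since $H_2(\Sigma)=0$ and $H_1(\Sigma)$ is torsion-free.

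Let $y\in H_2(M,\Sigma)$ correspond to $[\cO_Y]$. Up to sign, its image in $H_2(M,\partial M)$ is the class of a Lagrangian section $L$ \cite[Lemmas 4.3 and 4.20]{HK2}. Hence
$$
\sigma_{z*}y-y=\pm[\sigma_z(L)-L]\in H_2(M).
$$
The Lagrangian translation taking the reference section $L_0$ to $L$ commutes with $\sigma_z$. So this class is the image of $\pm[\sigma_z(L_0)-L_0]$ under an automorphism of $H_2(M)$.

By the definition of $\sigma_z$, the class $[\sigma_z(L_0)-L_0]$ maps to $z$ when $Q$ is identified with the quotient of $H_2(M)$ by the class of a torus fibre. Finally $z$ is primitive, because the elliptic fibration has a section.
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\subsection{Applications}

\begin{corollary}
For a word in compactly supported Lagrangian translations, nodal slide recombinations and the Dehn twists $\tau_{s_{C,a}}$, the following are equivalent:
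\begin{enumerate}
\item it is trivial in $\pi_0\Symp_c(M)$;
\item it acts trivially on $D^b\cF^\to(w)$;
\item it is a consequence of (R1)--(R3) and the relations in $Q\rtimes A$.
\end{enumerate}
\end{corollary}

\begin{proof}
Theorem \ref{thm:action} gives (3)$\Rightarrow$(1). The implication (1)$\Rightarrow$(2) is clear, and Theorem \ref{thm:splitting} gives (2)$\Rightarrow$(3).
\end{proof}

Following \cite[Section 2.4]{HK2}, let $\Auteq_cD(U)$ be the group of autoequivalences of $D(U)$ induced by elements of $\Auteq_cD(Y)$.

\begin{corollary}
We have $\Auteq_cD(U)\simeq G/Q_0$, and this group is the image of $\pi_0\Symp_c(M)$ in $\Auteq D^b\cW(M)$. If $D$ is not semi-definite, the surjection $\pi_0\Symp_c(M)\to\Auteq_cD(U)$ splits. In particular, \cite[Conjecture 1.5]{HK2} is true and \cite[Theorem 1.6]{HK2} holds unconditionally.
\end{corollary}

\begin{proof}
Combine Theorems \ref{thm:presentation} and \ref{thm:splitting} with Lemma \ref{lem:kernel}.
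\end{proof}

\end{document}
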